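# Sharp length and depth of the valleys of the nonlinear stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khoshnevisan, Kim and Mueller proved that the solution of $\partial_tu=\frac12\partial_x^2u+\sigma(u)\xi$, $u_0\equiv1$, is eventually below $\exp(-\Lambda_2t^{1/3})$ on an interval of length $\exp(\Lambda_1t^{1/3})$. Under the same hypotheses we replace $t^{1/3}$ by $t$ in both places and prove converse bounds of the same order. For convex or concave $\sigma$ we find the exact growth rate of the valley and its whole depth profile. If $\sigma'(0+)$ exists, then $t^{-1}\log u(t,0)\to-\sigma'(0+)^4/24$ almost surely. Under a mild further condition at $0$, the fluctuations of $\log u$ converge to the KPZ fixed point.

## 1. Introduction

Let $\xi$ be space-time white noise on $\mathbb R_+\times\mathbb R$, and let $u$ be the mild solution of
$$\partial_tu=\tfrac12\partial_x^2u+\sigma(u)\xi,\qquad u(0,\cdot)\equiv1.\tag{1}$$
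Throughout, $\sigma$ is Lipschitz, $\sigma(0)=0$, and $r(z)=|\sigma(z)|/z$ satisfies
$$\ell:=\inf_{z>0}r(z)>0 .$$
Every $\sigma$ allowed in [KKM] has these properties. For $h>0$, the half-length of the valley at the origin is
$$\mathscr L_h(t)=\sup\Big\{R>0:\sup_{|x|\le R}u(t,x)\le h\Big\},\qquad\sup\varnothing=0.$$

### Previous results

The main theorem of Khoshnevisan, Kim and Mueller [KKM] gives $\Lambda_1,\Lambda_2>0$ such that, almost surely for large $t$,
$$\sup_{|x|<\exp(\Lambda_1t^{1/3})}u(t,x)\le\exp(-\Lambda_2t^{1/3}).\tag{2}$$
They also show that $\liminf t^{-1}\log\mathscr L_h(t)<\infty$, and that $\sup_xu(t,x)\le\exp(-\Lambda_3t^{1/3})$ eventually for initial data with subgaussian tails. To my knowledge these are still the best results for general $\sigma$ on the line. Exponential decay is known on the torus [KKMS].

Much more is known for $\sigma(z)=z$, which is exactly solvable: the free energy [ACQ], fractional moments and upper tails [DT, GL], the dimension of the low level sets [GY], spatial extremes at fixed time [Ch, Pu], and convergence to the KPZ fixed point [QS, V, W]. We use some of these results as inputs. The main point of this paper is the nonlinear equation.

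### New results

Put
$$\alpha=\liminf_{z\downarrow0}r(z),\qquad\beta=\limsup_{z\downarrow0}r(z),\qquad m=\min\Big\{\beta,\ \limsup_{z\to\infty}r(z)\Big\},$$
so that $\ell\le\alpha\le\beta$ and $\ell\le m\le\beta$. Also put
$$\gamma(p)=\frac{p^3-p}{24},\qquad q=\frac1{\sqrt3},\qquad\kappa=-\min_{[0,1]}\gamma=-\gamma(q)=\frac1{36\sqrt3}.$$

**Theorem 1 (length).** For every $h>0$, almost surely,
$$\kappa\ell^4\le\liminf_{t\to\infty}\frac{\log\mathscr L_h(t)}t\le\limsup_{t\to\infty}\frac{\log\mathscr L_h(t)}t\le\kappa m^4 .$$

For $0<\nu\le\lambda$, let $p_*=p_*(\lambda,\nu)\in(0,q]$ solve $\lambda^4\gamma(p_*)=-\kappa\nu^4$, and let $c_*=\lambda^4p_*^3/12$. Then $c_*\le\kappa\nu^4$. For $0\le c\le\kappa\nu^4$ define
$$H_{\lambda,\nu}(c)=\inf_{0<p\le p_*}\frac{c+\lambda^4\gamma(p)}p=\begin{cases}\frac12\big(\frac32\lambda^2c\big)^{2/3}-\frac{\lambda^4}{24},&c\le c_*,\\[4pt](c-\kappa\nu^4)/p_*,&c\ge c_*.\end{cases}$$
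This function increases continuously from $-\lambda^4/24$ to $0$, and $H_{\lambda,\nu}(c)\le\sqrt3\,(c-\kappa\nu^4)$.

**Theorem 2 (depth).** For every $c\in[0,\kappa\ell^4]$, almost surely,
$$H_{\beta,m}(c)\le\liminf_{t\to\infty}\frac1t\log\sup_{|x|\le e^{ct}}u(t,x)\le\limsup_{t\to\infty}\frac1t\log\sup_{|x|\le e^{ct}}u(t,x)\le H_{\alpha,\ell}(c).$$
Moreover, $\liminf_{t\to\infty}t^{-1}\log u(t,0)\ge-\beta^4/24$ almost surely.

These theorems have the following consequences.

* **For every $\sigma$**, (2) improves to
$$\sup_{|x|\le\exp(\ell^4t/125)}u(t,x)\le\exp(-\ell^4t/72)\quad\text{for all large }t,\text{ a.s.}$$
The order $t$ is optimal in both places.
* **If $\sigma'(0+)$ exists**, then $t^{-1}\log u(t,0)\to-\sigma'(0+)^4/24$ almost surely.
* **If $\sigma$ is convex or concave on $[0,\infty)$**, then $r$ is monotone, so $\alpha=\beta$ and $m=\ell$. Both theorems then give exact limits. In particular $t^{-1}\log\mathscr L_h(t)\to\ell^4/(36\sqrt3)$. This rules out the possibility, raised in the arXiv version of [KKM], that the lower limit is $0$ for $\sigma(z)=z$.

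Thus linearization at $0$ predicts the depth at the origin but not, in general, the length. For $\sigma(z)=z+z/(1+|z|)$, the length exponent is 16 times smaller than for $\sigma(z)=2z$.

The next theorem gives the sharp rate for localized initial data.

**Theorem 3 (localized data).** Let $\tilde u$ solve the equation in (1) from a continuous $u_0\ge0$, $u_0\not\equiv0$, with $u_0(x)=O(|x|^{-N})$ at infinity for every $N$. Almost surely, all limit points of $t^{-1}\log\sup_x\tilde u(t,x)$ as $t\to\infty$ lie in $[-\beta^4/24,-\alpha^4/24]$.

Let $\mathfrak h$ be the KPZ fixed point with flat initial data, normalized as in [W]. Its one-point laws are continuous, and $\mathrm P(\mathfrak h(1,0)\le\zeta)=F_{\rm GOE}(2^{2/3}\zeta)$ [CQR].

**Theorem 4 (fluctuations).** Suppose that $r(z)=\lambda+o(|\log z|^{-2})$ as $z\downarrow0$. This holds, for example, if $\sigma'$ is Hölder continuous near $0$. Then, as $T\to\infty$,
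$$(T/2)^{-1/3}\Big[\log u\big(\lambda^{-4}T\tau,\ \lambda^{-2}2^{1/3}T^{2/3}y\big)+\frac{T\tau}{24}\Big]\Longrightarrow\mathfrak h(\tau,y)\tag{3}$$
in finite-dimensional distributions on $\tau>0$, $y\in\mathbb R$. In particular,
$$\mathrm P\Big(\log u(t,0)+\frac{\lambda^4t}{24}\le\frac\zeta2(\lambda^4t)^{1/3}\Big)\to F_{\rm GOE}(\zeta).$$

We do not decide whether the limit in Theorem 1 exists when $\ell<m$.

### Method and credits

As in [KKM], we view (1) as a linear equation with the random coefficient $r(u)$. We compare it with constant-coefficient equations through an exact martingale coupling (Lemma 6). Related comparison inequalities appear in [H, CFG, JKM, CK]. Splitting the noise to compare two constant coefficients is a familiar device; see for example [MSZ].

The sharp upper bound comes from a recursion linking two different fractional moments. Its use of blocks is in the spirit of [CV]. The lower bounds use a predictable Cramér tilt and a localization in the spirit of [CJK].

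## 2. Tools

Since $\sigma$ has constant sign on $(0,\infty)$, we may assume that it is positive there. Put $K=\sup_{z>0}r(z)<\infty$, $r(0)=\ell$ and $I_j=[j,j+1]$. Let $g_t$ be the heat kernel, $S_t$ the heat semigroup, $(\mathcal F_t)$ the filtration of $\xi$, and $\|\cdot\|_k$ the $L^k(\mathrm P)$ norm. Write
$$(g\circledast F)(t,x)=\int_0^t\!\!\int g_{t-s}(x-y)F(s,y)\,\xi(ds\,dy).$$
We use the standard facts that $u$ is continuous, Markov and stationary in $x$. We also use strict positivity and the comparison principle, which says that ordered initial data give ordered solutions [M, S].

### 2.1 Linear equations with random coefficients

A *coefficient* is a bounded, nonnegative, predictable field $a(t,x)$. Let $f$ be continuous with $0\le f(y)\le Ce^{|y|}$. Picard iteration gives a unique solution $v=v^{a,f}$ of
$$v(t,x)=S_tf(x)+(g\circledast(av))(t,x)$$
such that $\sup_{t\le T,x}e^{-|x|}\|v(t,x)\|_k<\infty$ for all $T$ and $k$. It is linear in $f$. We have $u=v^{r(u),1}$. For a constant coefficient $\lambda>0$ we write $Z^{\lambda,f}=v^{\lambda,f}$.

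**Lemma 5.** Let $T\ge1$ and $B,\theta\ge0$. Let $w>0$ satisfy $w(y)\le e^{\theta|x-y|}w(x)$ for all $x,y$. Let $D=g\circledast F$, where $F$ is predictable and $\sup_{s\le T}\|F(s,y)\|_{20}$ grows at most exponentially in $|y|$. If
$$\|F(s,y)\|_{20}\le B\|D(s,y)\|_{20}+w(y)\qquad(s\le T,\ y\in\mathbb R),$$
then, with $C=C(B,\theta)$,
$$\Big\|\sup_{[0,T]\times[x,x+1]}|D|\Big\|_{20}\le Ce^{CT}w(x).$$

*Proof.* Let $\mathcal K$ denote space-time convolution with $g^2$. By the Burkholder and Minkowski inequalities, $d=\|D\|_{20}^2$ satisfies $d\le C_0\mathcal K(d+w^2)$ with $C_0=C_0(B)$. Since $\int g_s(y)^2e^{2\theta|y|}dy\le(\pi s)^{-1/2}e^{\theta^2s}$,
$$\mathcal K(e^{\omega t}w^2)\le(\omega-\theta^2)^{-1/2}e^{\omega t}w^2\qquad(\omega>\theta^2).$$
Take $\omega=\theta^2+4C_0^2$ and iterate. The remainder $(C_0\mathcal K)^nd$ tends to $0$, by the same estimate for an exponential weight that dominates $d$. Hence $d\le e^{\omega t}w^2$, and so $\|F(s,y)\|_{20}\le Ce^{CT}w(y)$.

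Let $(t,x)$ and $(t',x')$ lie in a unit square in $[0,T]\times\mathbb R$. Put $\Delta(s,y)=g_{t-s}(x-y)-g_{t'-s}(x'-y)$, where $g_s=0$ for $s\le0$. We have the standard bounds
$$\iint\Delta^2\le C(|t-t'|^{1/2}+|x-x'|),\qquad\iint\Delta^2e^{4\theta|y-x|}\le Ce^{CT}.$$
Burkholder's inequality and Cauchy–Schwarz now give
$$\|D(t,x)-D(t',x')\|_{20}\le Ce^{CT}w(x)\,(|t-t'|+|x-x'|)^{1/8}.$$
Since $20/8>2$, Kolmogorov's criterion applies on each unit square. Summing over $\lceil T\rceil$ squares finishes the proof. ∎

For $D=v^{a,f}-v^{a',f}$ the integrand is $F=a'D+(a-a')v^{a,f}$. So Lemma 5 applies to this difference whenever $w(y)$ bounds $\|(a-a')v^{a,f}(s,y)\|_{20}$.

For bounded $f$, Lemma 5 also gives $\sup_ye^{-|y|}v^{a,f}(s,y)<\infty$ almost surely. We may therefore restart the equation at a time $s$ and apply our estimates conditionally on $\mathcal F_s$.

### 2.2 Known facts about constant coefficients

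**(P1)** [AJRS] The solution with coefficient $\lambda$ started from $f$ at time $s$ is $\int G^\lambda_{s,t}(x,y)f(y)\,dy$. The kernel $G=G^\lambda$ is continuous and strictly positive for $s<t$, and depends only on the noise in $[s,t]$. It satisfies the Chapman–Kolmogorov equation, and its law is invariant under space-time translations. Moreover,
$$G_{0,t}(x,y)\overset d=e^{-(x-y)^2/(2t)}G_{0,t}(0,0),\qquad G^\lambda_{s,t}(x,y)\overset d=\lambda^2G^1_{\lambda^4s,\lambda^4t}(\lambda^2x,\lambda^2y).$$
The second identity holds for the whole process.

**(P2)** For every $k\ge1$, $\|G_{0,t}(x,y)\|_k\le Ce^{Ct}g_t(x-y)$ [CD]. The supremum of $1/G$ over a compact subset of $\{s<t\}$ has moments of all orders ([AJRS, §3], based on [MF]).

**(P3)** As $t\to\infty$, $t^{-1}\log\mathrm E\,G_{0,t}(0,0)^p\to\lambda^4\gamma(p)$ for every $p>0$ [DT]. Also $t^{-1}\mathrm E\log G_{0,t}(0,0)\to-\lambda^4/24$. For the latter, convergence in probability is in [ACQ], and uniform integrability follows from the lower tail bound of [CG] and Markov's inequality.

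**(P4)** [W, Theorem 1.8] For $\lambda=1$ and $u=Z^{1,1}$, (3) holds in distribution in the locally uniform topology on $(0,\infty)\times\mathbb R$.

### 2.3 The coupling

**Lemma 6.** Let $v=v^{a,f}$ and $\lambda>0$. In each case below, an extension of the probability space carries a field $Z$ with the law of $Z^{\lambda,f}$ and a $\sigma$-field $\mathcal G$ with the stated property.

1. If $a\le\lambda$, then $v(t,x)=\mathrm E[Z(t,x)\mid\mathcal G]$ for all $(t,x)$.
2. If $a\ge\lambda$, then $Z(t,x)=\mathrm E[v(t,x)\mid\mathcal G]$ for all $(t,x)$.

*Proof.* Let $\xi'$ be an independent white noise. Put $\rho=a/\lambda$ in case 1 and $\rho=\lambda/a$ in case 2. By Lévy's characterization,
$$\eta=\rho\,\xi+\sqrt{1-\rho^2}\,\xi'$$
is a white noise for the joint filtration of $(\xi,\xi')$. Let $Z$ be the solution driven by $\eta$ with coefficient $\lambda$ and initial data $f$.

In case 1, $Z$ is the sum of $S_tf$, $g\circledast(aZ)$ and a stochastic integral against $\xi'$. Take $\mathcal G=\mathcal F_\infty$, so that conditioning on $\mathcal G$ means integrating out $\xi'$. This annihilates integrals against $\xi'$ and commutes with integrals against $\xi$. Both facts are clear for simple integrands and extend by the Itô isometry. So $\mathrm E[Z\mid\mathcal G]$ solves the equation for $v$, and equals $v$ by uniqueness.

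In case 2, let $\mathcal G$ be generated by $\eta$. For a deterministic, bounded, compactly supported $\chi$, let $\mathcal E_t=1+\int_0^t\!\int\mathcal E_s\chi\,d\eta$ be the exponential martingale. Put
$$U(t,x)=\mathrm E[v(t,x)\mathcal E_\infty]=\mathrm E[v(t,x)\mathcal E_t].$$
The covariation of $\xi$ and $\eta$ is $\rho\,ds\,dy$, and $a\rho=\lambda$. The Itô isometry therefore gives
$$U(t,x)=S_tf(x)+\lambda\int_0^t\!\!\int g_{t-s}(x-y)\chi(s,y)U(s,y)\,dy\,ds.$$
The function $\mathrm E[Z(t,x)\mathcal E_\infty]$ solves the same equation, so the two agree by Gronwall's lemma. The variables $\mathcal E_\infty$ span a dense subspace of $L^2(\mathcal G)$, and $Z$ is $\mathcal G$-measurable. The claim follows. ∎

In particular $v^{a,f}\ge0$, so $v^{a,f}$ is monotone in $f$. For a concave function $\Phi$ of finitely many values of the field, Jensen's inequality gives
$$\mathrm E\Phi(v^{a,f})\ge\mathrm E\Phi(Z^{\lambda,f})\ \text{ if }a\le\lambda,\qquad\mathrm E\Phi(v^{a,f})\le\mathrm E\Phi(Z^{\lambda,f})\ \text{ if }a\ge\lambda.\tag{4}$$
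The same holds for a concave nondecreasing function of the minimum of the field over a compact set $Q\subset\{t>0\}$. Indeed, $\min_Qv\ge\mathrm E[\min_QZ\mid\mathcal G]$ in case 1, and case 2 is symmetric.

Fix a continuous $\phi\not\equiv0$ with $0\le\phi\le\mathbf 1_{I_0}$. By (4), (P2) and Minkowski's inequality, uniformly over $a\le\lambda$,
$$\|v^{a,f}(t,x)\|_k\le Ce^{Ct}S_tf(x),\qquad\mathrm E\big(\min_Qv^{a,\phi}\big)^{-k}\le C_Q.\tag{5}$$
The constants may depend on $k$ and $\lambda$.

Define $Y^a(T)=\min_{I_0}v^{a,\phi}(T,\cdot)$. Given a block length $R$, let $Y_j$ be the minimum over $I_0$, at time $jR$, of the solution with coefficient $a$ started from $\phi$ at time $(j-1)R$. Linearity and monotonicity give
$$Y^a(nR)\ge Y_1\cdots Y_n.\tag{6}$$

**Lemma 7.** Let $\Gamma_p^\lambda(T)=\sum_{j\in\mathbb Z}\mathrm E\big(\int_{I_j}G^\lambda_{0,T}(0,y)\,dy\big)^p$. As $T\to\infty$:

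1. $\limsup T^{-1}\log\Gamma^\lambda_p(T)\le\lambda^4\gamma(p)$ for $0<p\le1$;
2. $T^{-1}\log\mathrm E\,Y^\lambda(T)^p\to\lambda^4\gamma(p)$ uniformly in $p\in[0,1]$;
3. $\liminf T^{-1}\mathrm E\log Y^\lambda(T)\ge-\lambda^4/24$.

*Proof.* We have
$$G_{0,T+1}(0,j)\ge\min_{y\in I_j}G_{0,1}(y,j)\cdot\int_{I_j}G_{1,T+1}(0,y)\,dy.$$
The two factors are independent. The first is positive, and its law does not depend on $j$. By (P1),
$$\Gamma_p^\lambda(T)\le C\sum_j\mathrm E\,G_{0,T+1}(0,j)^p\le C\sqrt{T+1}\;\mathrm E\,G_{0,T+1}(0,0)^p.$$
Part 1 follows from (P3). Next,
$$Y^\lambda(T+2)\ge\min_{I_0\times I_0}G_{T+1,T+2}\cdot\iint_{I_0\times I_0}G_{1,T+1}\cdot Y^\lambda(1),$$
again with independent factors. Apply Jensen's inequality to the double integral, with the concave functions $z^p$ and $\log z$. By (P1)–(P3), this gives part 3 and the pointwise lower bound in part 2.

The upper bound in part 2 follows from $\mathrm E\,Y^\lambda(T)^p\le\Gamma_p^\lambda(T)$. Finally, convex functions that converge pointwise on $[0,1]$ to a continuous limit converge uniformly. ∎

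## 3. Upper bounds on the solution

**Lemma 8.** Let $v=v^{a,f}$ with $a\le K$ and $f$ bounded. For $0<p\le1$, $t\ge1$ and $i\in\mathbb Z$,
$$\mathrm E\sup_{[t,t+1]\times I_i}v^p\le C(p,K)\sum_{j\in\mathbb Z}e^{-2p|i-j|}\,\mathrm E\,v(t,j)^p.$$

*Proof.* By conditioning on $\mathcal F_{t-1}$ and translating, it suffices to treat $t=1$ and $i=0$ for all $f\le Ce^{|y|}$. Put $N=\int e^{-2|y|}f(y)\,dy$. By (5), $\|v(s,y)\|_{20}\le CNe^{2|y|}$ for $s\in[\frac12,2]$. For $s\ge1$,
$$v(s,\cdot)=S_{s-1/2}\,v(\tfrac12,\cdot)+\big(g\circledast(av\mathbf 1_{(1/2,\infty)\times\mathbb R})\big)(s,\cdot).$$
On $[1,2]\times I_0$ the first term is at most $C\int e^{-3|y|}v(\frac12,y)\,dy$. Lemma 5 controls the second. So $\mathrm E\sup_{[1,2]\times I_0}v\le CN$. By Jensen's inequality and the subadditivity of $z^p$,
$$\mathrm E\sup_{[1,2]\times I_0}v^p\le CN^p\le C\sum_je^{-2p|j|}\Big(\int_{I_j}f\Big)^p\le C\sum_je^{-2p|j|}(S_1f(j))^p.$$
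The variable $X=v(1,j)$ has mean $S_1f(j)$, and $\|X\|_2\le C\,\mathrm EX$ by (5). Hölder's inequality gives $(\mathrm EX)^{2-p}\le\mathrm E[X^p]\,(\mathrm EX^2)^{1-p}$. Hence $(\mathrm EX)^p\le C\,\mathrm E[X^p]$. ∎

Put $M_p(t)=\mathrm E\,u(t,0)^p$, which is at most $1$ for $p\in(0,1]$. By stationarity and Lemma 8,
$$\mathrm E\sup_{[t,t+1]\times I_i}u^p\le C_pM_p(t)\qquad(t\ge1).\tag{7}$$
Since $r(u)\ge\ell$, (4) gives $M_q(t)\le\mathrm E\,Z^{\ell,1}(t,0)^q\le\Gamma^\ell_q(t)$. By Lemma 7,
$$\limsup_{t\to\infty}t^{-1}\log M_q(t)\le-\kappa\ell^4.\tag{8}$$
For small moments, the next result replaces $\ell$ by $\alpha$.

**Proposition 9.** If $0<p\le p_*(\alpha,\ell)$, then $\limsup_{t\to\infty}t^{-1}\log M_p(t)\le\alpha^4\gamma(p)$.

*Proof.* If $p=q$, then $\alpha=\ell$ and the claim is (8). So let $p<q$. Fix $T\ge1$ and $\nu\in(0,\alpha)$, and choose $z_0>0$ with $r\ge\nu$ on $(0,z_0]$.

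Condition on $\mathcal F_t$, where $t\ge1$. Put
$$f=u(t,\cdot),\qquad f_j=\max_{I_j}f,\qquad W=\sup_ye^{-|y|}f(y).$$
Let $v=u(t+\cdot,\cdot)$, which has coefficient $a=r(v)$. Let $v'$ be the solution with the same noise and initial data, and with coefficient $a'=a\vee\nu$. Since $a'\ge\nu$, (4) and subadditivity give
$$\mathrm E[v'(T,0)^p\mid\mathcal F_t]\le\sum_jf_j^p\;\mathrm E\Big(\int_{I_j}G^\nu_{0,T}(0,y)\,dy\Big)^p.$$

Next, $|a-a'|v\le\nu v\mathbf 1_{\{v>z_0\}}\le Cv^{q/p}$. By (5), for $s\le T$ the conditional $L^{20}$ norm of $v(s,y)^{q/p}$ is at most $C_T(We^{|y|})^{q/p}$. Lemma 5 therefore gives
$$\mathrm E\big[|v(T,0)-v'(T,0)|^p\mid\mathcal F_t\big]\le C_TW^q.$$

By (7), $\mathrm Ef_j^p\le C_pM_p(t)$ and $\mathrm EW^q\le C\sum_je^{-q|j|}\mathrm Ef_j^q\le CM_q(t)$. Since $v^p\le(v')^p+|v-v'|^p$, we obtain
$$M_p(t+T)\le C_p\,\Gamma_p^\nu(T)\,M_p(t)+C_TM_q(t)\qquad(t\ge1),$$
where $C_p$ does not depend on $T$. Iterating and using (8),
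$$\limsup_{t\to\infty}t^{-1}\log M_p(t)\le\max\big\{T^{-1}\log(C_p\Gamma_p^\nu(T)),\,-\kappa\ell^4\big\}.$$
Let $T\to\infty$ using Lemma 7, and then let $\nu\uparrow\alpha$. The bound becomes $\max\{\alpha^4\gamma(p),-\kappa\ell^4\}$, which equals $\alpha^4\gamma(p)$ because $p\le p_*$. ∎

**Proof of the upper bound in Theorem 2 and the lower bound in Theorem 1.** Let $0<p\le p_*(\alpha,\ell)$. By (7), Markov's inequality and a union bound,
$$\mathrm P\Big(\sup_{t\in[n,n+1]}\ \sup_{|x|\le e^{c(n+1)}}u(t,x)\ge e^{bn}\Big)\le Ce^{(c-pb)n}M_p(n).$$
By Proposition 9, this is summable when $b>(c+\alpha^4\gamma(p))/p$. Apply the Borel–Cantelli lemma and optimize over $p$ to get the bound $H_{\alpha,\ell}(c)$.

For $c<\kappa\ell^4$ this bound is negative, so $\mathscr L_h(t)\ge e^{ct}$ for all large $t$. ∎

**Proof of the upper bound in Theorem 3.** Replacing $\sigma$ by $\sigma(A\,\cdot)/A$ does not change $\ell$, $\alpha$ or $\beta$. So we may assume $u_0\le1$, and then $\tilde u\le u$. By Lemma 8 and Jensen's inequality, for $\varepsilon>0$,
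$$\mathrm E\sup_{[n,n+1]\times\mathbb R}\tilde u^p\le C\sum_j\mathrm E\,\tilde u(n,j)^p\le Ce^{\varepsilon n}M_p(n)+C\sum_{|j|>e^{\varepsilon n}}(S_nu_0(j))^p.$$
For every $N$ we have $S_nu_0(j)\le C_N|j|^{-N}+2e^{-j^2/(8n)}$. So the last sum decays faster than any exponential in $n$.

By Proposition 9 and Borel–Cantelli, the upper limit in Theorem 3 is at most $(\varepsilon+\alpha^4\gamma(p))/p$ for $p\le p_*(\alpha,\ell)$. Let $\varepsilon\downarrow0$ and then $p\downarrow0$. ∎

## 4. Lower bounds on the solution

### 4.1 A large deviation bound uniform in the coefficient

Define
$$J_\mu(b)=\max_{0\le p\le1}\{pb-\mu^4\gamma(p)\}.$$
This is continuous in $(\mu,b)$, and $J_\mu(0)=\kappa\mu^4$.

**Lemma 10.** Let $\mu\ge\ell$, $b<\ell^4/32$ and $\delta>0$. There are arbitrarily large integers $T$ such that, for every coefficient $a$ with $\ell\le a\le\mu$,
$$\mathrm P\big(Y^a(T)\ge e^{bT}\big)\ge e^{-(J_\mu(b)+\delta)T}.$$

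*Proof.* Choose $\varepsilon\in(0,\delta/4)$ so that $b'=b+\varepsilon$ satisfies $b'+4\varepsilon<\ell^4/32$. With $Y_j$ as in (6), put
$$X_j=\log Y_j,\qquad\psi_j(p)=\log\mathrm E[e^{pX_j}\mid\mathcal F_{(j-1)R}].$$
Note that $\gamma(\frac12)=-\frac1{64}$. By (4) and Lemma 7, we can fix an integer $R$, independent of $a$, such that
$$\psi_j(p)\ge(\mu^4\gamma(p)-\varepsilon)R\quad(0\le p\le1),\qquad\psi_j(\tfrac12)\le(-\ell^4/64+\varepsilon)R.\tag{9}$$
By (5), $\mathrm E[Y_j^{-1}+Y_j^2\mid\mathcal F_{(j-1)R}]\le C_R$. Together with (9), this gives $\psi_j''\le C_R'$ on $[0,1]$, with $C_R'$ independent of $a$ and $j$.

Let $p_j$ be the smallest maximizer on $[0,1]$ of the concave function $p\mapsto pb'R-\psi_j(p)$. It is $\mathcal F_{(j-1)R}$-measurable. By (9) and the choice of $\varepsilon$, this function is strictly larger at $\frac12$ than at $1$, so $p_j<1$. Therefore $\psi_j'(p_j)\ge b'R$, with equality if $p_j>0$. It follows that
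$$p_j\psi_j'(p_j)-\psi_j(p_j)=p_jb'R-\psi_j(p_j)\le(J_\mu(b)+2\varepsilon)R.$$

Define a probability measure $\mathrm Q$ on $\mathcal F_{nR}$ by
$$\frac{d\mathrm Q}{d\mathrm P}=\exp\sum_{j\le n}\big(p_jX_j-\psi_j(p_j)\big).$$
Under $\mathrm Q$, the variables $D_j=X_j-\psi_j'(p_j)$ are martingale differences with conditional variances $\psi_j''(p_j)\le C_R'$. By Chebyshev's inequality, the event
$$E=\Big\{\sum_{j\le n}D_j\ge-\varepsilon nR,\quad\sum_{j\le n}p_jD_j\le\varepsilon nR\Big\}$$
has $\mathrm Q(E)\ge\frac12$ for all $n\ge n_0$, with $n_0$ independent of $a$.

On $E$ we have $\sum_jX_j\ge bnR$ and $d\mathrm Q/d\mathrm P\le e^{(J_\mu(b)+3\varepsilon)nR}$. By (6),
$$\mathrm P\big(Y^a(nR)\ge e^{bnR}\big)\ge\mathrm P(E)\ge\tfrac12e^{-(J_\mu(b)+3\varepsilon)nR}.$$
Take $T=nR$ with $n$ large. ∎

### 4.2 Small and large bumps

Let $u^A$ solve the nonlinear equation from $A\phi$, where $A>0$, and put
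$$V_A(T)=A^{-1}\min_{I_0}u^A(T,\cdot).$$
Then $v=u^A/A$ equals $v^{a,\phi}$ with $a=r(u^A)\in[\ell,K]$, and $V_A(T)=Y^a(T)$. For fixed $T\ge1$,
$$\|V_A(T)-Y^{a\wedge\mu}(T)\|_{20}\to0\quad\begin{cases}\text{as }A\downarrow0,&\text{if }\mu>\beta,\\ \text{as }A\to\infty,&\text{if }\mu>\limsup_{z\to\infty}r(z).\end{cases}\tag{10}$$
Indeed, in the first case $r\le\mu$ on some $[0,z_0]$, so $(a-a\wedge\mu)v\le KAv^2/z_0$. In the second case $r\le\mu$ on some $[z_1,\infty)$, so $(a-a\wedge\mu)v\le Kz_1/A$. Now (10) follows from (5) and Lemma 5 with constant $w$.

Say that a solution *has level $A$ at time $s$* if it is at least $A\phi$ at that time. It then has every smaller level as well. By the comparison principle, after time $s$ it dominates the copy of $u^A$ driven by the noise after time $s$.

**Proposition 11.** For every $A>0$, almost surely $\liminf_{t\to\infty}t^{-1}\log u^A(t,0)\ge-\beta^4/24$.

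*Proof.* Fix $b<-\beta^4/24$. We have $\mathrm E\log^+Y^\mu(T)\le\mathrm EY^\mu(T)\le1$. So Lemma 7 gives $\mu>\beta$ and $T\ge1$ with $\mathrm E\log(Y^\mu(T)\wedge1)>bT$. By (4), this expectation does not decrease when $\mu$ is replaced by a coefficient bounded by $\mu$.

Now use (10), the negative moments in (5), and the inequality
$$|\log(x\wedge1)-\log(y\wedge1)|\le|x-y|(x^{-1}+y^{-1}).$$
They give $A_0\in(0,A]$ such that $\mathrm E\log(V_B(T)\wedge1)\ge bT$ for all $B\le A_0$.

Put $B_0=A_0$ and $B_{j+1}=B_j\,(V_{B_j}(T)\wedge1)$, where $V_{B_j}(T)$ is built from the noise after time $jT$. Then $u^A$ has level $B_j$ at time $jT$. The increments of $\log B_j$ have conditional means at least $bT$. By (5), they have bounded second moments. The martingale strong law gives $\liminf(jT)^{-1}\log B_j\ge b$.

Finally, by (5),
$$\mathrm P\Big(\min_{1\le s\le T+1}u^A(jT+s,0)\le j^{-2}B_j\Big)\le Cj^{-2}.$$
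Apply Borel–Cantelli and let $b\uparrow-\beta^4/24$. ∎

Since $u$ has level $1$ at time $0$, this proves the last assertion of Theorem 2, and hence its lower bound for $c=0$. Since $\tilde u$ has a positive random level at time $1$, conditioning on $\mathcal F_1$ gives the lower bound in Theorem 3. **Theorem 3 is proved.**

### 4.3 Persistent peaks

**Proposition 12.** Let $H=H_{\beta,m}$, $0<c\le\kappa m^4$ and $h>0$. Then
$$\liminf_{n\to\infty}\frac1n\log\mathrm P\Big(\min_{t\in[n,n+1]}u(t,0)\ge he^{H(c)n}\Big)\ge-c.$$

*Proof.* Let $c_*$ correspond to $(\beta,m)$. Put $p=(12(c\wedge c_*)/\beta^4)^{1/3}\le q$ and $b=\beta^4\gamma'(p)\le0$. Then $J_\beta(b)=\beta^4p^3/12=c\wedge c_*$ and $H(c\wedge c_*)=b$. Since $H$ is affine on $[c_*,\kappa m^4]$ and vanishes at $\kappa m^4$, there is $\theta\in[0,1]$ with
$$c=\theta\kappa m^4+(1-\theta)J_\beta(b),\qquad H(c)=(1-\theta)b.\tag{11}$$
We will hold a peak at a constant level for time about $\theta n$, and then let it decay like $e^{bt}$. Fix $\delta>0$. We use four estimates.

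**(a) Descent.** There are $T_1\ge1$ and $A_1>0$ such that
$$\mathrm P(V_A(T_1)\ge e^{bT_1})\ge e^{-(J_\beta(b)+\delta)T_1}\quad\text{for all }A\le A_1.$$
To see this, choose $\mu>\beta$ and $b'\in(b,\ell^4/32)$ with $J_\mu(b')<J_\beta(b)+\delta/2$. Apply Lemma 10 with $(\mu,b',\delta/4)$ to the coefficient $r(u^A)\wedge\mu$. Then let $A\downarrow0$ and use (10).

**(b) Holding.** There are $T_2\ge1$ and $A_2>0$ such that
$$\mathrm P(V_{A_2}(T_2)\ge1)\ge e^{-(\kappa m^4+\delta)T_2}.$$
The proof is that of (a), with $0$ in place of $b$ and with $\mu$ slightly larger than $m$. Take $A_2$ small if $m=\beta$, and large otherwise.

**(c) Finishing.** Put $T_3=T_1+T_2+2$. By (5), there is $\varepsilon_0>0$ such that
$$\mathrm P\Big(\min_{1\le t\le T_3}u^A(t,0)\ge\varepsilon_0A\Big)\ge\tfrac12\quad\text{for all }A>0.$$

**(d) Lifting.** Fix $B\ge A_2$ with $\varepsilon_0B(A_1\wedge A_2)\ge h$. Lemma 10, with $\mu=K$ and with $\ell^4/64$ in place of $b$, gives $T_4$ and $\varepsilon_1>0$ such that $\mathrm P(V_A(T_4)\ge B)\ge\varepsilon_1$ for all $A>0$.

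For large $n$, put
$$n'=n-2T_4-1,\qquad n_1=\lfloor(1-\theta)n'/T_1\rfloor,\qquad n_2=\lfloor\theta n'/T_2\rfloor.$$
Start from level $1$ at time $0$ and proceed as follows.

1. Use (d) to reach level $A_2$.
2. Use (b) $n_2$ times.
3. Use (a) $n_1$ times, starting from level $A_1\wedge A_2$.
4. Use (d) once more.

If all these steps succeed, then $u$ has level $B(A_1\wedge A_2)e^{(1-\theta)bn}$ at the time $s=2T_4+n_1T_1+n_2T_2$. Since $[n,n+1]\subset[s+1,s+T_3]$, estimate (c) then gives the desired event with conditional probability at least $\frac12$.

By successive conditioning and (11), the event has probability at least $\frac12\varepsilon_1^2e^{-(c+\delta)n}$. Let $\delta\downarrow0$. ∎

**End of the proofs of Theorems 1 and 2.** Fix $0<c\le\kappa m^4$ and $c'>c$, and put $h_n=he^{H(c)n}$. For integers $0\le i\le e^{c'n}/(3n^2)$, let $x_i=3in^2$ and let $u_i$ solve
$$u_i=1+g\circledast\big(\sigma(u_i)\mathbf 1_{\{|y-x_i|\le n^2\}}\big).$$
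The fields $u_i$ use disjoint parts of the noise, so they are independent.

The integrand of $D=u-u_i$ is bounded in absolute value by $\mathrm{Lip}_\sigma|D|+Ku\mathbf 1_{\{|y-x_i|>n^2\}}$. Apply Lemma 5 with $T=n+1$ and $w(y)=Ce^{Cn}e^{|y-x_i|-n^2}$. For large $n$ it gives
$$\mathrm P\Big(\max_{t\in[n,n+1]}|u-u_i|(t,x_i)>h_n\Big)\le e^{-n^2/2}.\tag{12}$$

By stationarity, (12) and Proposition 12 with $4h$ in place of $h$, each of the independent events
$$\Big\{\min_{t\in[n,n+1]}u_i(t,x_i)\ge3h_n\Big\}$$
has probability at least $e^{-cn-o(n)}$. The probability that none occurs is at most $\exp(-e^{(c'-c)n-o(n)})$. Sum (12) over $i$ and apply Borel–Cantelli. Almost surely, for all large $n$,
$$\text{some }x_i\in[0,e^{c'n}]\text{ satisfies }u(t,x_i)\ge2he^{H(c)n}\text{ for all }t\in[n,n+1].$$

For $c'\in(0,\kappa\ell^4]$, letting $c\uparrow c'$ gives the lower bound in Theorem 2 at $c'$.

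For $c=\kappa m^4$ we have $H(c)=0$, so $\mathscr L_h(t)\le e^{c't}$ for all large $t$. Letting $c'\downarrow\kappa m^4$ gives the upper bound in Theorem 1. ∎

## 5. Proof of Theorem 4

The idea is that the coefficient $r(u)$ is nearly constant inside the valley. We then apply (4) to Laplace transforms, which become distribution functions on the scale $T^{1/3}$.

Fix finitely many points $(\tau_i,y_i)$, and put $(t_i,x_i)=(\lambda^{-4}T\tau_i,\lambda^{-2}2^{1/3}T^{2/3}y_i)$. For a nonnegative field $v$, let $X(v)$ be the vector with entries
$$X_i(v)=(T/2)^{-1/3}\big[\log v(t_i,x_i)+T\tau_i/24\big].$$
Let $\mathsf F$ be the joint distribution function of $(\mathfrak h(\tau_i,y_i))_i$. It is continuous.

**Step 1: the coefficient is nearly constant.** Put $c_0=\kappa\ell^4/4$. By hypothesis,
$$\delta(s):=\sup_{0<z\le e^{-c_0s}}|r(z)-\lambda|=o(s^{-2}).$$
So we can choose integers $s=s_T\ge T^{1/4}$ such that
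$$s=o(T^{1/3}),\qquad\delta:=\delta(s)=o(T^{-2/3}).$$
Take $T$ so large that $\delta<\min(1,\lambda)$ and $s<\min_it_i$. Define the stopping time
$$\varsigma=\inf\Big\{t\ge s:\max_{|y|\le T^2}u(t,y)\ge e^{-c_0s}\Big\}.$$
By (7) and (8),
$$\mathrm P(\varsigma<\infty)\le CT^2e^{qc_0s}\sum_{n\ge s}M_q(n)\le CT^2e^{-2c_0s}\to0.$$

Let $a=r(u)$. Let $a'$ equal $a$ up to time $s$, and the projection of $a$ onto $[\lambda-\delta,\lambda+\delta]$ afterwards. Let $a''$ equal $a$ up to time $\varsigma$, and $a'$ afterwards. Put $v=v^{a',1}$.

By locality of stochastic integrals, applied to the Picard iterates, $v^{a'',1}=u$ on $\{\varsigma=\infty\}$. Also $a''=a'$ whenever $|y|\le T^2$. So Lemma 5 applies to $v^{a'',1}-v$ with $w(y)=Ce^{CT}e^{|y|-T^2}$. We conclude that
$$\mathrm P\Big(\max_i|u-v|(t_i,x_i)>e^{-T^2/2}\Big)\to0.\tag{13}$$

**Step 2: the two comparison fields.** For $\mu=\lambda\pm\delta$ and $t>s$, put
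$$Z_\pm(t,x)=\int G^\mu_{s,t}(x,y)\,u(s,y)\,dy.$$
We claim that $X(Z_\pm)$ converges in law to $\mathsf F$.

Let $U$ be either $u(s,\cdot)$ or $Z^{\mu,1}(s,\cdot)$. Then $U$ is independent of $G^\mu_{s,t}$, and $\mathrm EU(y)=1$. By (5) and a translate of (6) with $R=1$, also $\mathrm E[U(y)^{-1}]\le e^{Cs}$. Condition on $G^\mu_{s,t}$ and use Jensen's inequality. The ratio
$$\Theta=\frac{\int G^\mu_{s,t}(x,y)U(y)\,dy}{\int G^\mu_{s,t}(x,y)\,dy}$$
then satisfies $\mathrm E\Theta=1$ and $\mathrm E[\Theta^{-1}]\le e^{Cs}$. Hence $T^{-1/3}\log\Theta\to0$ in probability. Applying this to both choices of $U$ shows that $X(Z_\pm)-X(Z^{\mu,1})\to0$ in probability.

By (P1), the field $Z^{\mu,1}(t,x)$ has the law of $Z^{1,1}(\mu^4t,\mu^2x)$. Put $T'=(\mu/\lambda)^4T$, so that $T'=T+o(T^{1/3})$. Then $\mu^4t_i=T'\tau_i$ and $\mu^2x_i=2^{1/3}(T')^{2/3}y_i'$ with $y_i'\to y_i$. The claim follows from (P4).

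**Step 3: Laplace transforms.** For a vector $\zeta$, put
$$\Psi(v)=\exp\Big(-\sum_ie^{T\tau_i/24-(T/2)^{1/3}\zeta_i}\,v(t_i,x_i)\Big)=\exp\Big(-\sum_ie^{(T/2)^{1/3}(X_i(v)-\zeta_i)}\Big).$$
This is a convex function of $v$. For any nonnegative random fields $v_T$ and any $\varepsilon>0$,
$$\mathrm P(X(v_T)\le\zeta-\varepsilon)-o(1)\le\mathrm E\Psi(v_T)\le\mathrm P(X(v_T)\le\zeta+\varepsilon)+o(1),\tag{14}$$
where inequalities between vectors are coordinatewise. By Step 2, $\mathrm E\Psi(Z_\pm)\to\mathsf F(\zeta)$.

The field $v$ of Step 1 equals $u$ at time $s$, and its coefficient lies in $[\lambda-\delta,\lambda+\delta]$ afterwards. Applying (4) to $-\Psi$, conditionally on $\mathcal F_s$, gives
$$\mathrm E\Psi(Z_-)\le\mathrm E\Psi(v)\le\mathrm E\Psi(Z_+).$$
On nonnegative fields, $\Psi$ is bounded by $1$ and is Lipschitz with constant $e^{CT}$. So (13) implies $\mathrm E\Psi(u)-\mathrm E\Psi(v)\to0$.

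Thus $\mathrm E\Psi(u)\to\mathsf F(\zeta)$ for every $\zeta$. By (14) and the continuity of $\mathsf F$, the vector $X(u)$ converges in law to $\mathsf F$. ∎
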